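\documentclass[10pt]{amsart}

\usepackage[T1]{fontenc}
\usepackage{lmodern}
\usepackage[a4paper,margin=30mm]{geometry}
\usepackage{mathtools,amssymb}
\usepackage{enumitem}
\usepackage[hidelinks]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\CP}{\mathbb{CP}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\FF}{\mathbb{F}}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Ric}{Ric}
\DeclareMathOperator{\Bl}{Bl}

\title[Constant scalar curvature and holomorphic sectional curvature]
{Constant scalar curvature and nonnegative holomorphic sectional curvature}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
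We prove that a compact K\"ahler surface with constant scalar curvature and nonnegative holomorphic sectional curvature is locally symmetric. The dimension is optimal: in every dimension $n\ge3$ there is a nonhomogeneous compact K\"ahler manifold with constant scalar curvature and positive holomorphic sectional curvature, and for $n\ge5$ it can be chosen Einstein. We also classify the complete shrinking K\"ahler--Ricci soliton surfaces with nonnegative holomorphic sectional curvature. This answers the two-dimensional case of a question of Yang and Zheng.
\end{abstract}

\maketitle

\section{Introduction and main results}\label{introduction}

\subsection{Background and motivation}
Let $(M^n,g)$ be a connected K\"ahler manifold with K\"ahler form $\omega$ and complex dimension $n\ge2$. For $v\in T^{1,0}M$ and a unitary frame $e_1,\dots,e_n$, put
\[
Q(v):=R(v,\bar v,v,\bar v),\qquad
s:=\sum_{i,j}R(e_i,\bar e_i,e_j,\bar e_j).
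\]
Then $H(v)=Q(v)/|v|^4$ is the holomorphic sectional curvature and $s$ is the scalar curvature. In our normalization the metric with $\omega=i\partial\bar\partial\log(1+|z|^2)$ has $H=2$, and the Ricci form $\rho$ represents $2\pi c_1(M)$.

Canonical K\"ahler metrics of nonnegative curvature tend to be symmetric. Berger \cite{Berger} showed that a compact K\"ahler--Einstein manifold of positive sectional curvature is $\CP^n$ with a Fubini--Study metric. Bishop and Goldberg \cite{BG} replaced the Einstein condition by constancy of $s$, and Goldberg and Kobayashi \cite{GK} replaced sectional by bisectional curvature. Gray \cite{Gray} proved that a compact K\"ahler manifold with constant scalar curvature and nonnegative sectional curvature is locally symmetric. Mok and Zhong \cite{MZ} obtained the same conclusion for K\"ahler--Einstein metrics of nonnegative bisectional curvature.

The condition $H\ge0$ is much weaker, and the curvature terms in the Bochner formulas behind these theorems no longer have a sign. Hitchin \cite{Hitchin} found K\"ahler metrics with $H>0$ on all Hirzebruch surfaces $\FF_k$, and Zhang \cite{Zhang} recently found them on all rational surfaces. Rigidity is known under pinching: Wang \cite{Wang} proved that a compact K\"ahler surface with $H>0$ and local holomorphic pinching above $1/9$ is biholomorphic to $\CP^2$ or $\CP^1\times\CP^1$. In higher dimensions, Li and Petersen \cite{LP} showed that all invariant K\"ahler metrics on generalized flag manifolds have $H>0$, as part of a search for curvature conditions that might characterize these spaces. This raises the following problem.
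\begin{quote}
\emph{In which dimensions is every compact K\"ahler manifold with constant scalar curvature and $H>0$ homogeneous?}
\end{quote}
To our knowledge, it was not known even whether the K\"ahler--Einstein metric of a cubic surface can have $H>0$.

There is a parallel problem for solitons. Yang and Zheng \cite[Section~1]{YZ} computed $H$ for the shrinking solitons of Koiso--Cao and Feldman--Ilmanen--Knopf, and found that neither has $H>0$ in dimension two. They asked whether every complete shrinking K\"ahler--Ricci soliton with $H>0$ is compact.

\subsection{Main results}
Let $C\subset M$ be a smooth compact holomorphic curve with normal bundle $N$ and second fundamental form $\Pi$. We write $|\Pi|=|\Pi(e,e)|$ for a unit vector $e\in T^{1,0}C$. We say that $H\ge0$ \emph{along} $C$ if $Q\ge0$ on the whole of $T_p^{1,0}M$ for every $p\in C$. Set
\[
\kappa_n:=2\sqrt{\frac{2n}{n-1}}-2,\qquad\text{so that }\kappa_2=2.
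\]
Our classifications rest on a lower bound for the scalar curvature on negative curves.

\begin{theorem}\label{main1}
If $H\ge0$ along $C$ and $\deg N=-d$, then
\begin{equation}\label{main-bound}
\int_C s\,\omega\ \ge\ \kappa_n\Bigl(2\pi d+\int_C|\Pi|^2\,\omega\Bigr).
\end{equation}
\end{theorem}

On a surface with $s\equiv2$, this says that every $(-1)$-curve has area at least $2\pi$, which is exactly its area in the class $2\pi c_1(M)$. Together with Mori's cone theorem, this leads to our main result.

\begin{theorem}\label{main2}
Let $(M^2,g)$ be a compact K\"ahler surface with constant scalar curvature.
\begin{enumerate}[label=\textup{(\roman*)},leftmargin=*,itemsep=1pt]
\item If $H>0$, then $(M,g)$ is $\CP^2$ with a Fubini--Study metric, or $\CP^1\times\CP^1$ with a product of round metrics.
\item If $H\ge0$, then $(M,g)$ is as in \textup{(i)}, or is flat, or is covered by the product of $\CC$ and a round $\CP^1$. In particular, $g$ is locally symmetric.
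\end{enumerate}
\end{theorem}

\begin{remark}
The proof also locates the negative curvature; see Proposition~\ref{nonminimal}. For example, the K\"ahler--Einstein metric of a smooth cubic surface has $H<0$ in some direction at a point of one of the $27$ lines.
\end{remark}

The same estimate settles the question of Yang and Zheng for surfaces. No bound on the curvature is assumed.

\begin{theorem}\label{main3}
A complete gradient shrinking K\"ahler--Ricci soliton of complex dimension two with $H\ge0$ is one of the symmetric spaces $\CC^2$, $\CC\times\CP^1$, $\CP^1\times\CP^1$, $\CP^2$. In particular, if $H>0$, then it is compact and Einstein.
\end{theorem}

Finally, we show that the rigidity in Theorem~\ref{main2} stops at dimension two. This completes the answer to the first problem.

\begin{theorem}\label{main4}
For every $n\ge3$ there is a compact K\"ahler manifold of dimension $n$ with constant scalar curvature and $H>0$ whose group of biholomorphisms is not transitive. For every $n\ge5$ there is such a manifold that is K\"ahler--Einstein.
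\end{theorem}

We do not know whether nonhomogeneous K\"ahler--Einstein examples exist for $n=3,4$. We also leave the question of Yang and Zheng open for $n\ge3$.

\section{Scalar curvature estimate along negative curves}\label{estimate}

We use a technique from \cite[Section~2]{Wang}: an average of $H$ over phases is combined with the Chern--Weil formula for the normal bundle. Here we choose the average so that it produces the scalar curvature, and no pinching is needed.

\begin{lemma}\label{average}
Suppose that $Q\ge0$ on $T_p^{1,0}M$. Let $e,\nu_1,\dots,\nu_{n-1}$ be a unitary basis at $p$, and put $\Gamma=\sum_jR(e,\bar e,\nu_j,\bar\nu_j)$. Then
\begin{equation}\label{pointwise}
s(p)+\kappa_n\Gamma\ge0.
\end{equation}
If $n=2$ and equality holds, then $R(e,\bar\nu_1,e,\bar\nu_1)=0$.
\end{lemma}

\begin{proof}
Let $s'=\sum_{j,k}R(\nu_j,\bar\nu_j,\nu_k,\bar\nu_k)$, so that $s=H(e)+2\Gamma+s'$. For $t\ge0$, average $Q(e+\sqrt t\,w)$ over the unit vectors $w\in e^\perp$. Terms with unequal numbers of $w$ and $\bar w$ have mean zero. The means of $R(e,\bar e,w,\bar w)$ and $Q(w)$ are $\Gamma/(n-1)$ and $2s'/(n(n-1))$. Hence
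\begin{equation}\label{mean}
0\le H(e)+\frac{4t}{n-1}\,\Gamma+\frac{2t^2}{n(n-1)}\,s'.
\end{equation}
For $t^2=n(n-1)/2$, the right side equals $s+\kappa_n\Gamma$.

If $n=2$, then $t=1$. In the case of equality, the nonnegative function $\theta\mapsto Q(e+e^{i\theta}\nu_1)$ has mean zero, so it vanishes. Its coefficient of $e^{-2i\theta}$ is $R(e,\bar\nu_1,e,\bar\nu_1)$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{main1}]
Apply Lemma~\ref{average} with $e$ tangent to $C$. The curvature $R^N$ of the quotient metric on $N$ satisfies $\tr R^N(e,\bar e)=\Gamma+|\Pi|^2$. Therefore
\[
\int_C\Gamma\,\omega=-2\pi d-\int_C|\Pi|^2\,\omega,
\]
and \eqref{main-bound} is the integral of \eqref{pointwise} over $C$.
\end{proof}

K\"ahler--Einstein surfaces lie exactly on the borderline of \eqref{main-bound}. As usual, a $(-1)$-curve is a smooth rational curve of self-intersection $-1$.

\begin{corollary}\label{equality}
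Let $(M^2,g)$ be a K\"ahler surface with $\Ric=g$, and let $C$ be a $(-1)$-curve along which $H\ge0$. Then $C$ is totally geodesic, and at each of its points
\begin{equation}\label{model}
Q(v)=2\bigl(|v^\top|^2-|v^\perp|^2\bigr)^2,
\end{equation}
where $v^\top$ and $v^\perp$ are the components of $v$ tangent and normal to $C$. Moreover, the curvature tensor of $M$ is parallel along $C$.
\end{corollary}

\begin{proof}
By adjunction, $\int_C\omega=2\pi c_1(M)\cdot C=2\pi$. Since $s=2$, the left side of \eqref{main-bound} is $4\pi$. So $\Pi=0$, and \eqref{pointwise} is an equality at every point of $C$.

Let $e$ and $\nu$ be unit tangent and normal vectors. Lemma~\ref{average} gives
\[
R(e,\bar e,\nu,\bar\nu)=-1,\qquad R(e,\bar\nu,e,\bar\nu)=0.
\]
The Einstein equation then gives $H(e)=H(\nu)=2$. Since $\Pi=0$, the subbundle $T^{1,0}C$ is parallel along $C$, and so $R(e,\bar e,e,\bar\nu)=0$. Finally, $\Ric(e,\bar\nu)=0$ implies $R(e,\bar\nu,\nu,\bar\nu)=0$. This proves \eqref{model}.

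The tensor $R$ is determined by $Q$ through polarization, and the projections $v\mapsto v^\top$, $v\mapsto v^\perp$ are parallel along $C$. Hence so is $R$.
\end{proof}

As in \cite[Section~3]{Wang}, we exclude the borderline case at the intersection of two $(-1)$-curves. The argument there uses distinct Ricci eigenvalues, which an Einstein metric does not have. We use the Laplacian of the curvature tensor instead.

\begin{lemma}\label{crossing}
Let $(M^2,g)$ be a K\"ahler surface with $\Ric=g$. If two $(-1)$-curves $C$ and $C'$ meet transversely at a point, then $H\ge0$ cannot hold along both.
\end{lemma}

\begin{proof}
Suppose that it does. Let $p$ be the point, and choose a unitary basis $e_1,e_2$ at $p$ with $e_1$ tangent to $C$. By Corollary~\ref{equality} for $C'$, a unit tangent vector $v$ of $C'$ has $Q(v)=2$. By \eqref{model} for $C$, such a vector is proportional to $e_1$ or $e_2$. Transversality excludes $e_1$, so the two curves are orthogonal at $p$.

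Thus $T_pM$ has a real orthonormal basis in which each vector is tangent to $C$ or $C'$. The four geodesics in these directions stay in $C\cup C'$, so $R$ is parallel along each of them. Hence the rough Laplacian of $R$ vanishes at $p$. This Laplacian is a constant multiple of $\Delta=\frac12\sum_k(\nabla_k\nabla_{\bar k}+\nabla_{\bar k}\nabla_k)$.

On the other hand, the second Bianchi identity and $\nabla\Ric=0$ give
\[
\sum_k\nabla_{\bar k}\nabla_kR_{1\bar11\bar1}
=\sum_k\nabla_{\bar k}\nabla_1R_{k\bar11\bar1}
=\sum_k[\nabla_{\bar k},\nabla_1]R_{k\bar11\bar1}.
\]
Expanding the commutator and taking real parts, we obtain the standard formula (cf.\ \cite{MZ})
\[
\Delta R_{1\bar11\bar1}
=R_{1\bar11\bar1}+\sum_{k,l}|R_{1\bar k1\bar l}|^2-2\sum_{k,l}|R_{1\bar1k\bar l}|^2 .
\]
By \eqref{model}, the right side at $p$ equals $2+4-2(4+1)=-4$. This is a contradiction.
\end{proof}

\section{Classification in dimension two}\label{classification}

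We begin with the main case of Theorem~\ref{main2}.

\begin{proposition}\label{nonminimal}
Let $(M^2,g)$ be a compact K\"ahler surface with constant scalar curvature $s>0$ and $b_2(M)\ge3$. Then $H$ takes a negative value at a point of some $(-1)$-curve.
\end{proposition}

\begin{proof}
Assume that $H\ge0$ along every $(-1)$-curve, and rescale so that $s=2$. Then $\rho\wedge\omega=\omega^2$, so the class
\[
\eta:=[\omega]+2\pi K_M
\]
satisfies $\eta\cdot[\omega]=0$. In particular $K_M\cdot[\omega]<0$, which forces $h^{2,0}(M)=0$. Hence $M$ is projective and $H^2(M,\mathbb R)$ is spanned by divisor classes.

We claim that $\eta$ is nef. By the cone theorem \cite[Theorem~1.24]{KM}, the closed cone of curves is the sum of its part on which $K_M\ge0$ and its $K_M$-negative extremal rays. Clearly $\eta\ge0$ on the first part. A $K_M$-negative extremal ray is spanned by a $(-1)$-curve unless $M$ is $\CP^2$ or a $\CP^1$-bundle over a curve \cite[Theorem~1.28]{KM}. Both exceptions have $b_2\le2$. For a $(-1)$-curve $C$, Theorem~\ref{main1} gives $2\int_C\omega\ge4\pi$, and so
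\[
\eta\cdot C=\int_C\omega-2\pi\ge0.
\]
This proves the claim.

A nef class has $\eta^2\ge0$. Since $\eta\cdot[\omega]=0$, the Hodge index theorem yields $\eta=0$. We may therefore write $\rho-\omega=i\partial\bar\partial F$. Taking the trace shows that $F$ is harmonic, so $\Ric=g$.

Now $M$ is a del Pezzo surface with $b_2\ge3$, so it is obtained by blowing up at least two distinct points of $\CP^2$ in general position. The line through two of them lifts to a $(-1)$-curve that crosses their exceptional curves transversely. This contradicts Lemma~\ref{crossing}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{main2}]
It suffices to prove (ii), since the additional spaces listed there do not have $H>0$. The mean of $H$ over the unit sphere at a point is $s/3$. Thus $s\ge0$, and $g$ is flat if $s=0$. Assume from now on that $s>0$.

Suppose first that $b_1(M)>0$. This case also follows from the structure theory in \cite{Matsumura,ZZ}; we include the short Bochner argument. Let $\theta\ne0$ be a holomorphic $1$-form, let $V$ be the dual vector field of type $(1,0)$, and put $u=|\theta|^2$. Then
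\begin{equation}\label{bochner}
\partial\bar\partial u(v,\bar v)=|\nabla_v\theta|^2+R(v,\bar v,V,\bar V).
\end{equation}
Since $\theta$ is closed, $\int_M\partial\bar\partial u\wedge\theta\wedge\bar\theta=0$. Equivalently, $u\Delta u$ and $\partial\bar\partial u(V,\bar V)$ have the same integral. Therefore
\[
-\int_M|\partial u|^2\,\omega^2=\int_M\bigl(|\nabla_V\theta|^2+Q(V)\bigr)\,\omega^2.
\]
It follows that $u$ is constant and $Q(V)=0$. Apply \eqref{mean} to $e=V/|V|$, divide by $t$, and let $t\to0$. This gives $\Gamma\ge0$, and hence $\Ric(V,\bar V)\ge0$. The trace of \eqref{bochner} now shows that $\theta$ is parallel. By the de Rham theorem, the universal cover is the product of $\CC$ and a Riemann surface. The latter has constant curvature $s>0$, so it is a round $\CP^1$.

Suppose next that $b_1(M)=0$. As $K_M\cdot[\omega]<0$, all plurigenera vanish, and $M$ is rational by Castelnuovo's criterion. Proposition~\ref{nonminimal} gives $b_2(M)\le2$, so $M$ is $\CP^2$ or some $\FF_k$. By the Matsushima--Lichnerowicz theorem \cite[Chapter~2]{Besse}, the Lie algebra of holomorphic vector fields on $M$ is the complexification of the Lie algebra of Killing fields. In particular it is reductive, which excludes $\FF_k$ for $k\ge1$. In the two remaining cases, $g$ is invariant under a conjugate of $\mathrm{PU}(3)$ or of $\mathrm{PU}(2)\times\mathrm{PU}(2)$. It is therefore a Fubini--Study metric or a product of round metrics.
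\end{proof}

We turn to solitons. After scaling the metric and adding a constant to the potential $f$, a gradient shrinking K\"ahler--Ricci soliton satisfies
\begin{equation}\label{soliton}
\rho+i\partial\bar\partial f=\omega,\qquad s+|\partial f|^2=f.
\end{equation}
The field $X=\nabla^{1,0}f$ is holomorphic, and $J\nabla f$ is a Killing field. At a zero $q$ of $X$, the linearization of $X$ is the Hermitian endomorphism $(f_{i\bar j})$. In dimension two, \eqref{soliton} gives
\begin{equation}\label{critical}
f(q)=s(q)=2-\tr\nabla X(q).
\end{equation}

\begin{lemma}\label{minimum}
Let $(M^2,g,f)$ be a soliton as in \eqref{soliton}, with $H\ge0$ and $f$ nonconstant. Then no $(-1)$-curve passes through a minimum point of $f$.
\end{lemma}

\begin{proof}
Suppose that a $(-1)$-curve $C$ contains a minimum point $p$. By \eqref{soliton}, the area of $C$ is $2\pi$ and $s\le f$. Theorem~\ref{main1} then shows that the mean of $f$ over $C$ is at least $2$. We show that it is less than $2$.

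The normal bundle of $C$ has no nonzero holomorphic section, so $X$ is tangent to $C$. Let $\lambda,\mu\ge0$ be the eigenvalues of $\nabla X(p)$ in the directions tangent and normal to $C$. A Killing field is determined by its value and first derivative at one point, so $\lambda+\mu>0$.

If $\lambda=0$, the same fact applied on $C$ shows that $X|_C=0$. Then $f\equiv2-\mu<2$ on $C$ by \eqref{critical}.

If $\lambda>0$, then $X|_C$ has exactly one further zero $q$, with tangential eigenvalue $-\lambda$, and $f|_C$ attains its maximum there. Let $\mu'$ be the normal eigenvalue at $q$. Bott's residue formula for the normal bundle reads
\[
\frac{\mu}{\lambda}+\frac{\mu'}{-\lambda}=\deg N=-1,
\]
so $\mu'=\lambda+\mu$. By \eqref{critical}, $f(q)=2-\mu\le2$ and $f(p)<2$. Again the mean of $f$ is less than $2$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{main3}]
Li and Wang \cite{LW} proved that complete gradient shrinking K\"ahler--Ricci soliton surfaces have bounded curvature. Combined with \cite{CDS,BCCD}, this shows that every such surface is one of the following:
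\begin{enumerate}[label=\textup{(\alph*)},leftmargin=*,itemsep=1pt]
\item the standard soliton on $\CC^2$ or on $\CC\times\CP^1$;
\item a compact K\"ahler--Einstein surface;
\item the soliton of \cite{FIK} on $\Bl_0\CC^2$, or that of \cite{BCCD} on $\Bl_p(\CC\times\CP^1)$;
\item the Koiso--Cao soliton on $\FF_1$, or the Wang--Zhu soliton on $\CP^2$ blown up at two points.
\end{enumerate}
Case (b) is covered by Theorem~\ref{main2}. In cases (c) and (d), the metric is toric and $f$ is a nonconstant affine function of the moment map. We exclude them using Lemma~\ref{minimum}.

In case (c), $f$ is proper and bounded below, so it attains its minimum at a fixed point of the torus. On $\Bl_0\CC^2$, all fixed points lie on the exceptional curve. On $\Bl_p(\CC\times\CP^1)$, they lie on the singular fibre of the projection to $\CC$, which is a union of two $(-1)$-curves.

In case (d), the two moment polygons are
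\[
P=\{x,y\ge-1,\ |x+y|\le1\}\qquad\text{and}\qquad
P=\{|x|,|y|\le1,\ x+y\ge-1\}.
\]
Up to a constant, $f$ is the linear function $\ell$ that minimizes the strictly convex functional $\int_Pe^{-\ell}\,dx\,dy$; see \cite{WZ}. By symmetry, $\ell=c(x+y)$. For both polygons $\int_P(x+y)\,dx\,dy=2/3>0$, so $c>0$. Thus $f$ is minimal on the edge $x+y=-1$. The inward normal $(1,1)$ of this edge is the sum of those of its neighbours, so the corresponding curve is a $(-1)$-curve.
\end{proof}

\section{Nonhomogeneous examples in higher dimensions}\label{examples}

The metrics below come from Calabi's ansatz \cite{KS,HS}, and the Einstein ones are due to Sakane \cite{Sakane} and Koiso--Sakane \cite{KS}. Our task is to determine the sign of $H$. Similar computations appear in \cite{YZ} for Hirzebruch manifolds and in \cite{LP} for the Calabi curvature operator.

For $m\ge1$, let $M_m=\mathbb P\bigl(\OO\oplus\OO(-1,1)\bigr)$ over $\CP^m\times\CP^m$. Take affine coordinates $z,z'$ on the two factors and a fibre coordinate $w$ on $\OO(-1,1)$. Put
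\[
A_1=\log(1+|z|^2),\quad A_2=\log(1+|z'|^2),\quad
\omega_j=i\partial\bar\partial A_j,\quad t=\log|w|^2+A_1-A_2.
\]
Let $a>1$, and let $\varphi$ be a smooth function on $[-1,1]$ with
\begin{equation}\label{boundary}
\varphi>0\ \text{ on }(-1,1),\qquad \varphi(\pm1)=0,\qquad \varphi'(\pm1)=\mp1.
\end{equation}
Choose $F(t)$ so that $\tau=dF/dt$ takes values in $(-1,1)$ and solves $d\tau/dt=\varphi(\tau)$. By \eqref{boundary}, the form
\[
\omega=i\partial\bar\partial\bigl(aA_1+aA_2+F(t)\bigr)
=(a+\tau)\omega_1+(a-\tau)\omega_2+\varphi\,i\partial t\wedge\bar\partial t
\]
extends to a K\"ahler form on $M_m$; see \cite{KS,HS}. Write $u=a^2-\tau^2$ and $\psi=(\varphi u^m)'/u^m$, where primes on functions denote derivatives in $\tau$. In the coordinates $(\log w,z,z')$, the metric has determinant $\varphi u^me^{-(m+1)(A_1+A_2)}$. Hence
\begin{equation}\label{ricci}
\begin{aligned}
\rho&=(m+1-\psi)\omega_1+(m+1+\psi)\omega_2-\psi'\varphi\,i\partial t\wedge\bar\partial t,\\
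s&=\frac{2am(m+1)}{u}-\frac{(\varphi u^m)''}{u^m}.
\end{aligned}
\end{equation}

\begin{lemma}\label{criterion}
The metric $\omega$ has $H>0$ provided that, on all of $[-1,1]$,
\begin{equation}\label{sufficient}
\varphi''<0\qquad\text{and}\qquad E:=\varphi+\frac{2(\varphi')^2}{|\varphi''|}<a-1.
\end{equation}
\end{lemma}

\begin{proof}
The group $\mathrm U(m+1)\times\mathrm U(m+1)$ acts isometrically and is transitive on the base, so we may compute at $z=z'=0$. There the metric is diagonal in the coordinates $(\log w,z,z')$, with entries $\varphi$, $a+\tau$ and $a-\tau$. For a vector $v=(c,\xi_1,\xi_2)$, set
\[
x=\varphi|c|^2,\qquad y_j=|\xi_j|^2,\qquad \delta=y_1-y_2.
\]
Let $\Phi=aA_1+aA_2+F(t)$. The second, third and fourth derivatives of $F$ are $\varphi$, $\varphi\varphi'$ and $\varphi(\varphi\varphi')'$. Therefore
\[
\Phi_{v\bar vv\bar v}
=\varphi(\varphi\varphi')'|c|^4+4\varphi\varphi'|c|^2\delta+2\varphi\delta^2
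-2(a+\tau)y_1^2-2(a-\tau)y_2^2,
\]
and the covector $\Phi_{vv\bar k}$ has components $(\varphi\varphi'c^2,\ 2\varphi c\,\xi_1,\ -2\varphi c\,\xi_2)$. Since $Q(v)$ is the squared norm of this covector minus $\Phi_{v\bar vv\bar v}$, we find
\begin{equation}\label{quartic}
\begin{aligned}
Q(v)={}&-\varphi''x^2-4\varphi'x\delta-2\varphi\delta^2
+4\varphi x\Bigl(\frac{y_1}{a+\tau}+\frac{y_2}{a-\tau}\Bigr)\\
&+2(a+\tau)y_1^2+2(a-\tau)y_2^2.
\end{aligned}
\end{equation}
Discard the fourth term, which is nonnegative, and complete the square in $x$. Using $\delta^2\le y_1^2+y_2^2$, we get
\[
Q(v)\ge|\varphi''|\Bigl(x-\frac{2\varphi'\delta}{|\varphi''|}\Bigr)^2+2(a-1-E)(y_1^2+y_2^2).
\]
By \eqref{sufficient}, the right side is a positive definite quadratic form in $(x,y_1,y_2)$, uniformly for $\tau\in[-1,1]$. As $|v|^2=x+(a+\tau)y_1+(a-\tau)y_2$, the function $H$ has a positive lower bound over the dense set $\{|\tau|<1\}$. By continuity, the same bound holds on $M_m$.
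\end{proof}

\begin{proof}[Proof of Theorem~\ref{main4}]
First let $m=1$, and define $\varphi$ by
\[
\varphi u=\frac{a^2-1}{2}(1-\tau^2)+b(1-\tau^2)^2,\qquad
b=\frac{a^2+4a-1}{4(3a^2-1)}.
\]
Then \eqref{boundary} holds, and \eqref{ricci} gives
\[
s=\frac{a^2+4a-1+4b-12b\tau^2}{a^2-\tau^2}=12b.
\]
As $a\to\infty$, we have $\varphi\to(1-\tau^2)/2$ in $C^2([-1,1])$. Hence $\varphi''\to-1$ and $E\to(1+3\tau^2)/2$ uniformly. So \eqref{sufficient} holds for large $a$, and the threefold $M_1$ carries a K\"ahler metric with constant scalar curvature and $H>0$.

Next let $m\ge2$ and $a=m+1$, and define $\varphi$ by
\[
\varphi u^m=\frac{u^{m+1}-(a^2-1)^{m+1}}{2(m+1)}.
\]
Then $\psi=-\tau$ and \eqref{boundary} holds, so $\rho=\omega$ by \eqref{ricci}. Differentiation gives
\[
\varphi'=-k\tau,\qquad
k=\frac1{m+1}\left(1+m\Bigl(\frac{a^2-1}{u}\Bigr)^{m+1}\right).
\]
Here $0<k\le1$, and $\tau k'>0$ for $\tau\ne0$. Consequently
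\[
\varphi\le\frac{1-\tau^2}{2},\qquad
-\varphi''=k+\tau k'>0,\qquad
\frac{(\varphi')^2}{|\varphi''|}\le\tau^2,
\]
and the last inequality is strict for $\tau\ne0$. It follows that $E<2\le a-1$ on $[-1,1]$. Thus $M_m$, which has dimension $2m+1$, carries a K\"ahler--Einstein metric with $H>0$ for every $m\ge2$.

To reach all the stated dimensions, take $M_1\times\CP^{n-3}$ and $M_2\times\CP^{n-5}$, with the Fubini--Study factor scaled so that $\Ric=g$. These products have constant scalar curvature, and the second is Einstein. They have $H>0$ because $Q$ is additive on products.

Each of these manifolds contains a smooth divisor $\{w=0\}$ whose normal bundle has degree $-1$ on a line in the first factor $\CP^m$. On that line, the tangent bundle has $\OO(-1)$ as a quotient. So it is not generated by holomorphic vector fields, and the group of biholomorphisms is not transitive.
\end{proof}

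\begin{remark}
The Einstein profile above is also defined for $m=1$ and $a=2$. At $\tau=-1$ and $y_2=0$, formula \eqref{quartic} then becomes $\frac53x^2-4xy_1+2y_1^2$, which is negative for $x=y_1>0$. So this family contains no K\"ahler--Einstein threefold with $H\ge0$.
\end{remark}

\end{document}
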